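\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{subsection}

\begin{document}

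\title{\textsc{Class Numbers, Twined Traces and Cyclic Class Groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $\ell$ an odd prime, the Cohen--Lenstra heuristics predict that every finite abelian $\ell$-group is the $\ell$-class group of infinitely many imaginary quadratic fields. Here we prove this for all non-trivial cyclic $\ell$-groups. We first let a group of order $\ell$ act on a space of automorphic forms, in such a way that its twined traces are sums of class numbers that are all divisible by $\ell^n$. We then use Galois representations to show that these class numbers are not all divisible by $\ell^{n+1}$. The argument applies to the CM extensions of any totally real field, with arbitrary local conditions at finitely many places.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:int}

Cheng, Duncan and Mertens \cite{CDM1,CDM2} regard imaginary quadratic class numbers as dimensions of virtual modules for finite groups, and obtain arithmetic information from the traces of the non-identity elements. In this work we take up a question that they do not consider: Which groups occur as $\ell$-class groups of imaginary quadratic fields? We show that all the non-trivial cyclic $\ell$-groups do.

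\subsection{Motivation}\label{sec:int-mtv}

Let $\ell$ be an odd prime, and for $K$ an imaginary quadratic field let $A(K)$ be the Sylow $\ell$-subgroup of its class group. Cohen and Lenstra \cite{CL} predict that each finite abelian $\ell$-group $A$ occurs as $A(K)$ for a proportion
\begin{gather}
\frac{1}{\#\operatorname{Aut}(A)}\prod_{i\geq 1}(1-\ell^{-i})
\end{gather}
of all such fields (see \cite{Ell} for a recent survey). It is already difficult to show that a given non-trivial $A$ occurs at all, because the known methods bound $A(K)$ from one side only.

Lower bounds go back to Nagell \cite{Nag} (see also \cite{AC,Yam,Sou}). One finds an element of $K$ that generates the $\ell^n$-th power of an ideal, but is not itself an $\ell$-th power. For example, $\alpha=\frac12(1+\sqrt{-31})$ generates the cube of an ideal of norm $2$, and $\alpha/\overline\alpha$ is not a cube modulo the primes above $7$, so $\QQ(\sqrt{-31})$ has an ideal class of order $3$. This method gives infinitely many $K$ such that $A(K)$ contains $\ZZ/\ell^n\ZZ$. It does not say whether $A(K)$ contains anything else.

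Upper bounds go back to Hartung \cite{Har}. One evaluates a sum of class numbers, and finds that it is not divisible by $\ell$. This gives infinitely many $K$ with $A(K)$ trivial. Kohnen and Ono \cite{KO} made this quantitative, and Wiles \cite{Wil} and Beckwith--Raum--Richter \cite{BRR} added local conditions. Recently Ho\`ang \cite{Hoa} obtained upper bounds on the $\ell$-adic valuations of relative class numbers over totally real fields. None of these works forces $A(K)$ to be non-trivial.

The situation is better at the prime $2$, where genus theory is available. Dominguez, Miller and Wong \cite{DMW}, answering a question of Hajir, proved that every non-trivial cyclic $2$-group is the $2$-class group of infinitely many imaginary quadratic fields, and Smith \cite{Smi} went on to determine the distribution of $2$-class groups. For odd $\ell$ we are led to ask:
\begin{enumerate}
\item Are there infinitely many $K$ for which $A(K)$ is cyclic and non-trivial?
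\item If so, can the order of $A(K)$ be prescribed?
\end{enumerate}
To the best of our knowledge the first question has been open for every $\ell\geq5$, and the second for every odd $\ell$.

\subsection{Methods}\label{sec:int-mth}

In \cite{CDM2} the twined traces on a class number module are built from class numbers of higher level together with cusp forms, and the group action ties these together by congruences. An arithmetic conclusion is then drawn from the non-vanishing of a single multiplicity. Our argument has a loosely similar shape, although we use none of the theorems of op.\ cit.

Our group $\Delta$ is cyclic of order $\ell$. It acts by diamond operators, at an auxiliary prime $r$, on the automorphic forms of a definite quaternion algebra. We grade by the Hecke operators $\Psi_p$ that record the trace of the $\ell^n$-th power of Frobenius. By a \emph{twined trace} we mean the trace of a non-identity $\delta\in\Delta$ composed with a product of the $\Psi_p$. There are then three steps.

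First, the trace formula writes each twined trace as a sum of class numbers. The operators $\Psi_p$ supply each contributing field with an element that generates an $\ell^n$-th power of an ideal, and $\delta$ prevents that element from being an $\ell$-th power. So Nagell's argument applies to every term. (Yamamoto \cite{Yam} used power residues in a similar way.) Thus, if $\ZZ/\ell^n\ZZ$ never occurs as $A(K)$, then all the twined traces are divisible by an extra factor of $\ell$.

Second, we choose the level so that a certain residual Galois representation has exactly one automorphic lift. Here we use level raising, following Ribet \cite{Rib} and Taylor \cite{Tay1}, and we annihilate a Selmer group, following Ramakrishna \cite{Ram} (see also \cite{Tay2,KR}). Adding the level at $r$ produces a free $\ZZ_\ell[\Delta]$-module, as in the method of Taylor and Wiles \cite{TW}.

Third, we compare the trace on one non-trivial isotypic component for $\Delta$ with the trace on the trivial component. A commutator of inertia elements at $r$ lets us compute the valuation of the difference exactly, and it is too small to allow the extra factor of $\ell$.

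The use of the trace formula and Galois representations together, for the study of class numbers modulo $\ell$, is due to Wiles \cite{Wil}. What is new here is that the sums have forced divisibility term by term, and that their exact valuation can still be detected.

\subsection{Results}\label{sec:int-res}

We answer both questions of \S~\ref{sec:int-mtv} positively. According to Corollary \ref{cor:main}, \emph{for every odd prime $\ell$ and every $n\geq1$ there are infinitely many imaginary quadratic fields $K$ with}
\begin{gather}\label{eqn:main}
A(K)\cong\ZZ/\ell^n\ZZ.
\end{gather}
In particular, every power $\ell^n$ exactly divides infinitely many imaginary quadratic class numbers.

Our main result, Theorem \ref{thm:main}, is more general. It establishes (\ref{eqn:main}) for the relative $\ell$-class groups of infinitely many CM extensions of an arbitrary totally real field, and it allows the completions of $K$ to be prescribed at any finite set of finite places, including those above $2$ and $\ell$.

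The method does not reach non-cyclic groups, and we do not prove a lower bound for the number of fields satisfying (\ref{eqn:main}) up to a given discriminant.

\subsection{Overview}

A guide to our notation appears in \S~\ref{sec:not}. In \S~\ref{sec:prp} we collect what we need about class groups (\S~\ref{sec:prp-cls}), automorphic forms (\S~\ref{sec:prp-aut}) and traces (\S~\ref{sec:prp-trc}), and construct an auxiliary elliptic curve (\S~\ref{sec:prp-crv}). The main arguments are in \S~\ref{sec:res}. We choose the level in \S~\ref{sec:res-rig}, study the action of $\Delta$ in \S~\ref{sec:res-mod}, and prove the main theorem in \S~\ref{sec:res-cyc}.

\section{Notation}\label{sec:not}

\begin{footnotesize}
\begin{list}{}{\itemsep -1pt \labelwidth 14ex \leftmargin 16ex}
\item[$A(K)$] The relative $\ell$-class group of a CM extension $K$ of $F$. See \S~\ref{sec:prp-cls}.
\item[$\cA(Q)$, $\cB$] Sets of automorphic representations. See \S\S~\ref{sec:res-rig}--\ref{sec:res-mod}.
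\item[$\Gamma_F$, $\Gamma_v$, $I_v$] The absolute Galois group of $F$, and a decomposition and inertia group at $v$.
\item[$\Delta$] A cyclic group of order $\ell$. See \S~\ref{sec:res-mod}.
\item[$E$, $\rb$] An elliptic curve over $F$, and the action of $\Gamma_F$ on $E[\ell]$. See \S~\ref{sec:prp-crv}.
\item[$\eps$] The $\ell$-adic cyclotomic character, or its reduction.
\item[$F$] A totally real field. Its places are finite unless we say otherwise.
\item[$\Frob_v$] An arithmetic Frobenius element at $v$.
\item[$\theta_\pi$] The function $\sigma\mapsto\tr\rho_\pi(\sigma^N)$. See (\ref{eqn:theta}).
\item[$h^i$] The dimension of $H^i$ over $\FF_\ell$.
\item[$\ell$, $n$, $N$] An odd prime, a positive integer, and $N:=\ell^n$.
\item[$\lambda$] We set $\lambda:=\zeta-1$ for a fixed primitive $\ell$-th root of unity $\zeta$.
\item[$\nu$] The valuation on $\overline\QQ_\ell$ with $\nu(\ell)=1$. Its valuation ring is $\overline\ZZ_\ell$.
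\item[$\OO_v$, $\varpi_v$, $q_v$] The integers of $F_v$, a uniformizer, and the order of the residue field.
\item[$\Sigma$, $\chi_v$] The bad places of $E$, and characters attached to them. See \S~\ref{sec:prp-crv}.
\item[$\St$] The Steinberg representation of $\PGL_2(F_v)$.
\item[$V$] The trace zero endomorphisms of $E[\ell]$. See \S~\ref{sec:prp-crv}.
\item[$\Psi_p$] A Hecke operator. See (\ref{eqn:Psi}).
\end{list}
\end{footnotesize}

\section{Preparation}\label{sec:prp}

From now on we fix a totally real field $F$, an odd prime $\ell$ and an integer $n\geq1$, and set $N:=\ell^n$.

\subsection{Class Groups}\label{sec:prp-cls}

A \emph{CM extension} is a totally imaginary quadratic extension $K$ of $F$. Let $A(K)$ be the Sylow $\ell$-subgroup of the cokernel of $\Cl(F)\to\Cl(K)$. Since $\ell$ is odd, we may identify $A(K)$ with the group of ideal classes of $\ell$-power order that are inverted by complex conjugation. We use Nagell's argument in the following form.

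\begin{lem}\label{lem:nagell}
Let $K$ be a CM extension containing no primitive $\ell$-th root of unity. Suppose that $z\in K$ satisfies $z\overline z=1$, has valuation divisible by $N$ at every place of $K$, and is not an $\ell$-th power in $K$. Then $A(K)$ has an element of order $N$.
\end{lem}
\begin{proof}
Write $(z)=\mathfrak c^N$. Then $\mathfrak c\overline{\mathfrak c}=(1)$, so the class of $\mathfrak c$ lies in $A(K)$. If $\mathfrak c^{N/\ell}=(y)$ then $z=uy^\ell$ for a unit $u$, and $z^2=z/\overline z=(u/\overline u)(y/\overline y)^\ell$. Here $u/\overline u$ is a root of unity by Kronecker's theorem, and its order is prime to $\ell$. So $z^2$ is an $\ell$-th power, and hence so is $z$, a contradiction.
\end{proof}

\subsection{Automorphic Forms}\label{sec:prp-aut}

Fix an isomorphism $\overline\QQ_\ell\cong\mathbb C$. Let $\Pi$ be the set of cuspidal automorphic representations of $\PGL_2$ over $F$ whose archimedean components are all the discrete series of weight $2$. We identify finite order characters of $F_v^\times$ and $\Gamma_v$ by class field theory.

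\begin{pro}\label{pro:galois}
For each $\pi\in\Pi$ there is a continuous representation $\rho_\pi:\Gamma_F\to\GL_2(\overline\QQ_\ell)$, with determinant $\eps$, that has the following properties.
\begin{enumerate}
\item If $v\nmid\ell$ then the Frobenius semisimplification of $\rho_\pi|_{\Gamma_v}$ matches $\pi_v$ under the local Langlands correspondence. If moreover $\pi_v$ is unramified then so is $\rho_\pi|_{\Gamma_v}$, and $\tr\rho_\pi(\Frob_v)$ is the eigenvalue $a_v(\pi)$ of the Hecke operator $T_v$.
\item If $v$ is any place and $\pi_v=\St\otimes\chi$, then $\rho_\pi|_{\Gamma_v}$ has a stable line with character $\chi\eps$ and quotient $\chi$.
\item If $v\mid\ell$ and $\pi_v$ is unramified, then $\rho_\pi|_{\Gamma_v}$ arises from an $\ell$-divisible group over $\OO_v$.
\end{enumerate}
\end{pro}
For $v\nmid \ell$ see \cite{Car,Tay1}. For $v\mid\ell$ the compatibility with local Langlands is proved in \cite{Ski}. Part 2 follows from it by weak admissibility, and part 3 follows because crystalline representations with Hodge--Tate weights $0$ and $1$ arise from $\ell$-divisible groups \cite{Kis}.

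Now let $B$ be a totally definite quaternion algebra over $F$. Let $G$ be the algebraic group $B^\times/F^\times$, and set $G_v:=G(F_v)$ and $X:=G(F)\backslash G(\Af)$. By \cite{JL} the locally constant functions on $X$ decompose, with multiplicity one, into
\begin{itemize}
\item characters $\chi\circ\Nrd$ with $\chi^2=1$, and
\item the transfers of those $\pi\in\Pi$ that are discrete series wherever $B$ ramifies.
\end{itemize}
We use the same name for $\pi$ and its transfer. At a ramified place $\St\otimes\chi$ transfers to $\chi\circ\Nrd$. For $\pi=\chi\circ\Nrd$ we set $\rho_\pi:=\chi\oplus\chi\eps$. In all cases define
\begin{gather}\label{eqn:theta}
\theta_\pi(\sigma):=\tr\rho_\pi(\sigma^N).
\end{gather}

\subsection{Traces}\label{sec:prp-trc}

Every quaternion algebra $B$ that we use will be totally definite, and ramified at a place $v_1$ with $q_{v_1}\equiv1\bmod\ell$.

\begin{lem}\label{lem:torsion}
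No quadratic extension of $F$ in $B$ contains a primitive $\ell$-th root of unity, and $G(F)$ has no element of order $\ell$.
\end{lem}
\begin{proof}
The place $v_1$ splits completely in $F(\zeta)\neq F$, but does not split in any quadratic subfield of $B$. If $x\in B^\times$ had order $\ell$ in $G(F)$ then $x/\overline x$ would be a primitive $\ell$-th root of unity in $F(x)$.
\end{proof}

Let $U=\prod_vU_v$ be a compact open subgroup of $G(\Af)$. The groups $G(F)\cap xUx^{-1}$ are finite, and have order prime to $\ell$ by Lemma \ref{lem:torsion}. Let $\phi=\bigotimes_v\phi_v$, where $\phi_v:G_v\to\ZZ$ is compactly supported and $U_v$-bi-invariant, and is the indicator function of $U_v$ for almost all $v$. Then $\phi$ acts on functions on the finite set $X/U$ by $(\phi f)(x)=\sum_{g\in G(\Af)/U}\phi(g)f(xg)$.

Given $1\neq\gamma\in G(F)$, let $K_\gamma\subset B$ be the CM extension generated by a lift $\tilde\gamma$, and let $z_\gamma\in K_\gamma$ be the quotient of $\tilde\gamma$ by its conjugate. Let $Z\subset G$ be the torus $K_\gamma^\times/F^\times$, and let $Z_v^c$ be the maximal compact subgroup of $Z_v:=Z(F_v)$. Define the integers
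\begin{gather}\label{eqn:orb}
O_v(\gamma):=\sum_{x\in Z_v\backslash G_v/U_v}\phi_v(x^{-1}\gamma x)\,[Z_v^c:Z_v\cap xU_vx^{-1}].
\end{gather}
This is the orbital integral of $\phi_v$ for the measures that give $U_v$ and $Z_v^c$ volume $1$.

\begin{pro}\label{pro:trace}
If $\phi(1)=0$ then
\begin{gather}\label{eqn:trace}
\tr\phi=\sum_{\gamma}u_\gamma\,\#A(K_\gamma)\prod_vO_v(\gamma),
\end{gather}
where $\gamma$ runs over the non-trivial conjugacy classes of $G(F)$, only finitely many terms are non-zero, and each $u_\gamma$ is a unit of $\ZZ_{(\ell)}$.
\end{pro}
\begin{proof}
Counting fixed points gives
\[
\tr\phi=\sum_{x\in X/U}\frac{1}{\#(G(F)\cap xUx^{-1})}\sum_{\gamma\in G(F)}\phi(x^{-1}\gamma x),
\]
which is a finite sum. The centralizer of $\gamma\neq1$ in $G(F)$ contains $Z(F)$ with index $e_\gamma\in\{1,2\}$. So the conjugacy class of $\gamma$ contributes $e_\gamma^{-1}\operatorname{vol}(Z(F)\backslash Z(\Af))\prod_vO_v(\gamma)$. With $Z^c:=\prod_vZ_v^c$ the volume is
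\[
\frac{\#(Z(F)\backslash Z(\Af)/Z^c)}{\#(Z(F)\cap Z^c)}.
\]
The denominator is prime to $\ell$ by Lemma \ref{lem:torsion}. The group in the numerator is the quotient of $\Cl(K_\gamma)$ by the image of $\Cl(F)$ and the classes of the ramified primes. The squares of the latter come from $F$, so the Sylow $\ell$-subgroup is $A(K_\gamma)$.
\end{proof}

Suppose that $B$ is split at a place $p\nmid\ell$, and $U_p=\PGL_2(\OO_p)$. Let $T_p^{(k)}$ be the indicator function of the image in $G_p$ of the integral matrices with determinant of valuation $k$, and set
\begin{gather}\label{eqn:Psi}
\Psi_p:=T_p^{(N)}-q_pT_p^{(N-2)}.
\end{gather}

\begin{lem}\label{lem:Psi}
The eigenvalue of $\Psi_p$ on $\pi^U$ is $\theta_\pi(\Frob_p)$. If $\phi_p=\Psi_p$ and $O_p(\gamma)\neq0$, and $p$ splits in $K_\gamma$, then $z_\gamma$ has valuation $\pm N$ at the places above $p$.
\end{lem}
\begin{proof}
Let $\alpha$ and $\beta$ be the eigenvalues of $\rho_\pi(\Frob_p)$. Then $T_p^{(k)}$ acts by $\sum_{i=0}^k\alpha^i\beta^{k-i}$, and $\alpha\beta=q_p$, so $\Psi_p$ acts by $\alpha^N+\beta^N$.

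Now let $\pm j$ be the valuations of $z_\gamma$ above $p$, with $j\geq0$. As $N$ is odd, $O_p(\gamma)\neq 0$ forces $j$ to be odd. On the tree of $G_p$ the element $\gamma$ translates an axis by $j$, and moves a vertex at distance $m$ from the axis by $j+2m$. For odd $k$ the orbital integral of $T_p^{(k)}$ counts the vertices moved by at most $k$, modulo the unit translation along the axis. There is one such class of vertices with $m=0$, and there are $(q_p-1)q_p^{m-1}$ for each $m\geq1$. So the count is $q_p^{(k-j)/2}$ if $j\leq k$, and $0$ otherwise. The two terms of (\ref{eqn:Psi}) therefore give $0$ unless $j=N$.
\end{proof}

\subsection{An Elliptic Curve}\label{sec:prp-crv}

Let $S$ be a finite set of places that contains every place above $6\ell$, and also a place $v_1\nmid6\ell$ with $q_{v_1}\equiv1\bmod\ell$.

\begin{pro}\label{pro:curve}
There is a modular elliptic curve $E$ over $F$ with the following properties.
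\begin{enumerate}
\item At each bad place the reduction is multiplicative, and the minimal discriminant has valuation $1$.
\item The reduction is split multiplicative at each $v\in S$, and non-split multiplicative at some place $v_2\notin S$.
\item The image of $\Gamma_F$ in $\operatorname{Aut}(E[\ell])$ contains $\SL_2(\FF_\ell)$.
\end{enumerate}
\end{pro}
\begin{proof}
Choose $v_2\notin S$ such that $-1$ is not a square modulo $v_2$, and choose $v_3\notin S\cup\{v_2\}$ in the same narrow ideal class as $v_2$. For $a\in\OO_F$ consider $E:y^2+xy=x^3+a$. It has $c_4=1$, $c_6=-1-864a$ and discriminant $-a(1+432a)$. We require that
\[
\ord_v(a)=1\ \text{ for }v\in S\cup\{v_3\},\qquad \ord_{v_2}(1+432a)=1,
\]
and that $a(1+432a)$ generates a square-free ideal.

To see that such an $a$ exists, fix a residue class satisfying the displayed conditions, and count its elements in a box of side $R$ in $F\otimes\mathbb R$. Put $d=[F:\QQ]$. Each remaining prime $\mathfrak p$ excludes two classes modulo $\mathfrak p^2$, and only primes with $q_{\mathfrak p}\ll R^{d/2}$ matter. Distinct elements of such a class are at distance $\gg q_{\mathfrak p}^{2/d}$, so the class has $O(R^d/q_{\mathfrak p}^2+1)$ elements in the box. Thus the primes with $q_{\mathfrak p}>Y$ exclude $O(R^d/Y+R^{d/2})$ elements. Since $\prod_{\mathfrak p}(1-2/q_{\mathfrak p}^2)>0$, some $a$ survives when $Y$, and then $R$, are large.

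Part 1 now holds because $c_4=1$. At a place dividing $a$ the reduction $y(y+x)=x^3$ is split. At $v_2$ we have $-c_6\equiv-1$, so the reduction is non-split. This gives part 2.

For a bad place $v$ let $\chi_v$ be the unramified character of $\Gamma_v$ that is trivial if the reduction is split, and quadratic otherwise. Let $m\in\{3,\ell\}$. By the theory of the Tate curve \cite[Ch.~V]{Sil} there is an exact sequence of $\Gamma_v$-modules
\begin{gather}\label{eqn:tate}
0\to\mu_m\to E[m]\otimes\chi_v\to\ZZ/m\ZZ\to0,
\end{gather}
whose class is the Kummer class of a uniformizer. It does not split, so $E[m]$ has a unique $\Gamma_v$-stable line.

Suppose that $E[m]$ has a $\Gamma_F$-stable line, with quotient character $\psi$. Then $\psi|_{\Gamma_v}=\chi_v$ at every bad place, and these include the places above $m$. So $\psi$ is unramified at all finite places. But $\psi(\Frob_{v_2})=-1$ and $\psi(\Frob_{v_3})=1$, contrary to the choice of $v_3$. Hence $E[m]$ is irreducible. The image of $I_{v_1}$ has order $m$, so the image of $\Gamma_F$ contains $\SL_2(\FF_m)$ by \cite[Prop.~15]{Ser}.

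Finally, an elliptic curve over a totally real field is modular if its $3$-torsion is absolutely irreducible over $F(\mu_3)$, according to \cite[Thm.~3]{FLS}. The case $m=3$ shows that this applies to $E$.
\end{proof}

Fix such an $E$. Let $\Sigma\supset S\cup\{v_2\}$ be its set of bad places, and let $\chi_v$ be as in the proof. Let $\rb$ be the representation of $\Gamma_F$ on $E[\ell]$, and let $V$ be the module of trace zero endomorphisms of $E[\ell]$. Then $V$ is absolutely irreducible under $\SL_2(\FF_\ell)$, and is self-dual for the trace form. Say that $\pi$ is \emph{congruent to $E$} if the semisimplified reduction of $\rho_\pi$ is $\rb\otimes\overline\FF_\ell$. Such a $\pi$ is not one-dimensional.

\begin{lem}\label{lem:local}
Let $\pi$ be congruent to $E$, and let $v\in\Sigma$. Then $\pi_v$ is not unramified, and if $\pi_v=\St\otimes\chi$ then $\chi=\chi_v$.
\end{lem}
\begin{proof}
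The second claim follows from Proposition \ref{pro:galois}(2) and the uniqueness of the stable line in (\ref{eqn:tate}), since quadratic characters are distinct modulo $\ell$. The first claim holds for $v\nmid\ell$ because $\rb$ is ramified at $v$.

Suppose that $v\mid\ell$ and $\pi_v$ is unramified. By Proposition \ref{pro:galois}(3), $E[\ell]$ extends to a finite flat group scheme over $\OO_v$. Taking the closure of $\mu_\ell$ exhibits it as an extension of some $\mathcal G_2$ by some $\mathcal G_1$. The generic isomorphism $\ZZ/\ell\ZZ\to\mathcal G_2$ extends over $\OO_v$, and by Cartier duality so does $\mathcal G_1\to\mu_\ell$. Pulling back and pushing out, we see that (\ref{eqn:tate}) comes from an extension of $\ZZ/\ell\ZZ$ by $\mu_\ell$ over $\OO_v$. Its class is then the Kummer class of a unit, which is a contradiction.
\end{proof}

\section{Results}\label{sec:res}

We keep the notation of \S~\ref{sec:prp-crv}. In \S\S~\ref{sec:res-rig}--\ref{sec:res-mod} we describe the spectral side of the trace formula, and in \S~\ref{sec:res-cyc} we compare it with the class numbers.

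\subsection{Rigidity}\label{sec:res-rig}

Fix a complex conjugation $c\in\Gamma_F$. Call a place $u\notin\Sigma$ \emph{admissible} if $\rb(\Frob_u)$ is conjugate to $\rb(c)$. Then $q_u\equiv-1\bmod\ell$ and $\tr\rb(\Frob_u)=0$. We set $\chi_u:=1$ for admissible $u$.

For a finite set $Q$ of admissible places let $\cA(Q)$ be the set of $\pi\in\Pi$ that are congruent to $E$, satisfy $\pi_v=\St\otimes\chi_v$ for $v\in\Sigma\cup Q$, and are unramified elsewhere. Our first objective is the following.

\begin{thm}\label{thm:rigid}
There is a finite set $Q$ of admissible places such that $\cA(Q)$ has exactly one element.
\end{thm}

To study $\cA(Q)$ let $B_Q$ be the totally definite quaternion algebra whose finite ramified places are $\Sigma\cup Q$ or $(\Sigma\setminus\{v_2\})\cup Q$, according to parity. Define the \emph{standard level} $U=\prod_vU_v$ by taking
\begin{itemize}
\item $U_v=G_v$ for $v\in Q$,
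\item $U_{v_2}$ an Iwahori subgroup if $B_Q$ is split at $v_2$, and
\item $U_v$ the image of the units of a maximal order at all other places.
\end{itemize}
Suppose that $\pi$ is congruent to $E$ and $v\in\Sigma\cup Q$. By Lemma \ref{lem:local}, $\pi_v^{U_v}$ is a line if $\pi_v=\St\otimes\chi_v$, and is zero otherwise.

Let $M$ be a module of $\ZZ_\ell$-valued functions on $X$ of some fixed level. Write $M_\fm$ for its localization at the ideal generated by $\ell$ and the $T_v-\tr\rb(\Frob_v)$, for $v$ away from the level. This is the direct summand of $M$ accounted for by the $\pi$ that are congruent to $E$.

\begin{pro}\label{pro:raise}
For every finite set $Q$ of admissible places, $\cA(Q)$ is not empty.
\end{pro}
\begin{proof}
The set $\cA(\emptyset)$ contains the representation attached to $E$. Suppose that $\pi\in\cA(Q)$, and that $u\notin Q$ is admissible. We work on $B_Q$, with $U$ the standard level. Let $U'\subset U$ be obtained by replacing $U_u$ with an Iwahori subgroup, and let $w\in G_u$ be the Atkin--Lehner involution. Let $M$ be the module of $\ZZ_\ell$-valued functions on $X/U$, and let $M'$ be the module of such functions $h$ on $X/U'$ with $wh=-h$. Define $d:M\to M'$ by $df:=f-wf$, and let $d^*:M'\to M$ be the sum over $U/U'$. Then
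\[
d^*d=q_u+1-T_u.
\]
Pair functions by summing their product, with each point weighted by the inverse of the order of its stabilizer. These pairings are perfect on $M$ and $M'$ by Lemma \ref{lem:torsion}. The $T_v$ are self-adjoint, and $2d^*$ is adjoint to $d$.

If $df\equiv0\bmod\ell$ then $f\bmod\ell$ is invariant under $U_u$ and $w$, which generate $G_u$. By strong approximation it factors through the reduced norm, so it is a combination of characters $\chi\circ\Nrd$. These are not congruent to $E$. Thus $d$ is injective on $M_\fm/\ell M_\fm$, and so $d^*:M'_\fm\to M_\fm$ is surjective.

If $d^*$ were also injective on $M'_\fm$, then $d$, $d^*$ and $d^*d$ would all be isomorphisms after localization. But $d^*d$ has the eigenvalue $q_u+1-a_u(\pi)$ on $M_\fm$, and this is not a unit. So some $\pi'$ congruent to $E$ contains a non-zero $U'$-fixed vector $h$ with $wh=-h$ and $d^*h=0$.

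If $\pi'_u$ were unramified then $h$ would be a multiple of $df$ for a spherical vector $f$, and $a_u(\pi')=q_u+1$ would follow. This is impossible for an infinite-dimensional representation. So $\pi'_u=\St\otimes\chi$ with $\chi$ unramified. Since $w$ acts on its Iwahori-fixed line by $-\chi(\varpi_u)$, we have $\chi=1$. Hence $\pi'\in\cA(Q\cup\{u\})$.
\end{proof}

To bound $\cA(Q)$ from above we use a Selmer group. For $v\in\Sigma$, or $v$ admissible, choose a basis of $E[\ell]$ in which
\[
\chi_v\otimes\rb|_{\Gamma_v}=\begin{pmatrix}\eps&b\\0&1\end{pmatrix}.
\]
This representation is not scalar, because $b\neq0$ for $v\in\Sigma$, and $\eps\neq1$ for admissible $v$. Let $V^+\cong\FF_\ell(1)$ be the strictly upper triangular matrices in $V$, and let $L_v$ be the image of $H^1(\Gamma_v,V^+)$ in $H^1(\Gamma_v,V)$.

Define $\Sel(Q)\subset H^1(\Gamma_F,V)$ by the local conditions $L_v$ at $v\in\Sigma\cup Q$, and the unramified condition elsewhere. Define $\Sel^*(Q)\subset H^1(\Gamma_F,V(1))$ by the annihilators of these conditions under local duality.

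\begin{pro}\label{pro:selmer}
There is a finite set $Q$ of admissible places with $\Sel(Q)=0$.
\end{pro}
\begin{proof}
\emph{Dimensions.} Let $H=\diag(1,-1)$, and let $J$ be the lower triangular elementary matrix. Modulo $V^+$ the group $\Gamma_v$ fixes $H$, and sends $J$ to $\eps^{-1}(J+bH)$. Since $\rb|_{\Gamma_v}$ is not scalar we get $h^0(\Gamma_v,V/V^+)=1$. The long exact sequence and Kummer theory now give
\[
\dim L_v-h^0(\Gamma_v,V)=h^1(\Gamma_v,V^+)-h^0(\Gamma_v,V^+)-1=
\begin{cases}[F_v:\QQ_\ell]&\text{if }v\mid\ell,\\0&\text{otherwise.}\end{cases}
\]
The Greenberg--Wiles formula \cite[(8.7.9)]{NSW} states that, for any choice of local conditions, the dimension of the Selmer group exceeds that of the dual Selmer group by
\begin{gather}\label{eqn:GW}
h^0(\Gamma_F,V)-h^0(\Gamma_F,V(1))+\sum_v\left(\dim L_v-h^0(\Gamma_v,V)\right).
\end{gather}
Here $v$ runs over all places, and $L_v$ denotes the condition chosen at $v$. The first two terms vanish, as do the terms with an unramified condition, and each real place contributes $-1$. So $\dim\Sel(Q)=\dim\Sel^*(Q)$ for every $Q$.

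\emph{Restriction.} The group $H^1(\Gamma_{v_1},V^+)$ is spanned by the Kummer classes of units, which are unramified, together with the class of $b$. The latter is a multiple of the coboundary of $H$, so it vanishes in $H^1(\Gamma_{v_1},V)$. Comparing dimensions, we see that $L_{v_1}$ is the unramified subspace. Hence so is its annihilator.

Let $\Gamma':=\ker\rb$, which acts trivially on $V$ and $V(1)$. Let $f$ be a class in $\Sel(Q)$ or $\Sel^*(Q)$ that vanishes on $\Gamma'$. Then $f$ is inflated from $\rb(\Gamma_F)$. Being unramified at $v_1$, it vanishes on $\rb(I_{v_1})$, which is a Sylow $\ell$-subgroup of $\rb(\Gamma_F)$. So $f=0$. By irreducibility, a non-zero class therefore maps $\Gamma'$ onto $V$, or onto $V(1)$.

\emph{Descent.} Suppose that $s:=\dim\Sel(Q)>0$, and take cocycles $f$ and $f^*$ that represent non-zero classes in $\Sel(Q)$ and $\Sel^*(Q)$. Choose a basis with $\rb(c)=\diag(-1,1)$. Write $V=V^+\oplus V^0\oplus V^-$ for the decomposition into strictly upper triangular, diagonal and strictly lower triangular matrices.

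For $\sigma\in\Gamma'$ we have $f(\sigma c)=f(\sigma)+f(c)$, and similarly for $f^*$. So the $V^0$-component of $f(\sigma c)$ vanishes on just one coset of a subgroup of index $\ell$ in $\Gamma'$. The same holds for the $V^-(1)$-component of $f^*(\sigma c)$. Since $\ell>2$, some $\sigma$ makes both components non-zero.

By Chebotarev's theorem there is a place $u\notin\Sigma\cup Q$ whose Frobenius agrees with $\sigma c$ on the extension cut out by $\rb$, $f$ and $f^*$. This place is admissible. The decomposition of $V$ is stable under $\Gamma_u$, which acts trivially on $V^0$ and $V^-(1)$. We have $L_u=H^1(\Gamma_u,V^+)$, and its annihilator $L_u^\perp$ consists of the classes with trivial $V^-(1)$-component. Thus $f|_{\Gamma_u}\notin L_u$ and $f^*|_{\Gamma_u}\notin L_u^\perp$.

Define $\Sel'\supset\Sel(Q)$ by enlarging the condition at $u$ to $L_u+H^1_{\rm ur}(\Gamma_u,V)$. This increases (\ref{eqn:GW}) by $1$. The new dual Selmer group lies in $\Sel^*(Q)$ and omits $f^*$, so it has dimension at most $s-1$. Hence $\dim\Sel'\leq s$, and $\Sel'=\Sel(Q)$. Now $\Sel(Q\cup\{u\})$ lies in $\Sel'$ and omits $f$, so it has dimension less than $s$. The result follows by induction.
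\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Take $Q$ as in Proposition \ref{pro:selmer}. By Proposition \ref{pro:raise} it suffices to show that any $\pi,\pi'\in\cA(Q)$ coincide. Realize $\rho=\rho_\pi$ and $\rho'=\rho_{\pi'}$ over the integers $\OO$ of a finite extension of $\QQ_\ell$, with uniformizer $\varpi$ and residue field $k$, so that both reduce to $\rb\otimes k$. Suppose that $\rho\equiv\rho'\bmod\varpi^m$ with $m\geq1$. Then $\rho'\equiv(1+\varpi^mf)\rho\bmod\varpi^{m+1}$ for a cocycle $f$ with values in $V\otimes k$, unramified outside $\Sigma\cup Q$.

Let $v\in\Sigma\cup Q$. By Proposition \ref{pro:galois}(2) there is a basis in which $\chi_v\otimes\rho|_{\Gamma_v}=\left(\begin{smallmatrix}\eps&b\\0&1\end{smallmatrix}\right)$. The corresponding stable line for $\rho'$ has the same reduction as the first basis vector, so it is spanned by a vector $(1,x)^{\rm t}$. Reducing modulo $\varpi^m$ we get
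\[
b(g)x\equiv(\eps(g)-1)x\equiv0\bmod\varpi^m\qquad(g\in\Gamma_v).
\]
Since $\rb|_{\Gamma_v}$ is not scalar, $x\equiv0\bmod\varpi^m$. So, after conjugation by a matrix congruent to $1$ modulo $\varpi^m$, the restriction $\rho'|_{\Gamma_v}$ is upper triangular with the same diagonal as $\rho|_{\Gamma_v}$. That is, the class of $f|_{\Gamma_v}$ lies in $L_v\otimes k$.

Thus the class of $f$ lies in $\Sel(Q)\otimes k=0$, and a conjugate of $\rho'$ agrees with $\rho$ modulo $\varpi^{m+1}$. By induction $\tr\rho=\tr\rho'$, so $\pi=\pi'$ by strong multiplicity one.
\end{proof}

\subsection{Modules}\label{sec:res-mod}

Fix $Q$ as in Theorem \ref{thm:rigid}, and let $\pi_0$ be the element of $\cA(Q)$. Choose a place $r\notin\Sigma\cup Q$ such that $\rb(\Frob_r)$ is an element of order $4$ in $\SL_2(\FF_\ell)$. Then $q_r\equiv1\bmod\ell$, and $\rb(\Frob_r)$ has distinct eigenvalues.

Let $\Delta$ be the multiplicative group of the residue field at $r$, modulo $\ell$-th powers. It is cyclic of order $\ell$. Let $U_0(r)\subset\PGL_2(F_r)$ be the standard Iwahori subgroup, and let $U_1(r)$ be the kernel of the surjection
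\begin{gather}\label{eqn:Delta}
U_0(r)\to\Delta,\qquad\begin{pmatrix}a&*\\ *&d\end{pmatrix}\mapsto a/d.
\end{gather}
Let $\cB$ be defined in the same way as $\cA(Q)$, except that at $r$ we require only that $\pi_r^{U_1(r)}\neq0$.

Suppose that $\pi\in\cB$. Then $\pi_r$ is not supercuspidal, since it has a vector fixed by the pro-unipotent radical of $U_0(r)$. It is not a twist of $\St$, since then $\rb(\Frob_r)$ would have equal eigenvalues by Proposition \ref{pro:galois}(2). So $\pi_r$ is induced from a pair $(\mu,\mu^{-1})$, where $\mu|_{\OO_r^\times}$ factors through a character $\xi_\pi$ of $\Delta$, well-defined up to inversion. As a representation of $\Delta$ we have
\begin{gather}\label{eqn:xi}
\pi_r^{U_1(r)}\cong\xi_\pi\oplus\xi_\pi^{-1}.
\end{gather}
The character $\xi_\pi$ is trivial exactly when $\pi=\pi_0$. Fix a non-trivial character $\xi$ of $\Delta$.

\begin{thm}\label{thm:module}
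There are exactly two representations $\pi_1,\pi_2\in\cB$ with $\xi_\pi=\xi^{\pm1}$. Moreover, there are $\sigma\in\Gamma_F$ and $y\in\overline\FF_\ell^\times$ such that $\theta_{\pi_0}(\sigma)=0$, and such that, for $i=1$ and $i=2$, the number
\begin{gather}\label{eqn:exact}
\frac{\theta_{\pi_i}(\sigma)}{N\lambda^2}
\end{gather}
belongs to $\overline\ZZ_\ell$ and reduces to $y$.
\end{thm}

For the proof we need an elementary estimate.

\begin{lem}\label{lem:lucas}
Let $g\in\GL_2(\overline\ZZ_\ell)$ have determinant $-1$ and trace $t$, with $\nu(t)=\frac{2}{\ell-1}$. Then $\tr(g^N)=Nt(1+x)$ with $\nu(x)>0$.
\end{lem}
\begin{proof}
For odd $N$ the standard expansion of the Lucas polynomial is
\[
\tr(g^N)=\sum_{j=0}^{(N-1)/2}\frac{N}{2j+1}\binom{\frac{N-1}2+j}{2j}t^{2j+1}.
\]
The term with $j=0$ is $Nt$. For $j\geq1$ we have $\nu(2j+1)\leq\frac{2j}{\ell-1}<\nu(t^{2j})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:module}]
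Work on $B_Q$, and let $U$ be the standard level with $U_r$ replaced by $U_1(r)$. By Lemma \ref{lem:torsion} the group $\Delta$ acts freely on $X/U$. So the module $M$ of $\ZZ_\ell$-valued functions on $X/U$ is free over the local ring $\ZZ_\ell[\Delta]$, and so is its summand $M_\fm$. Therefore all characters of $\Delta$ have the same multiplicity in
\[
M_\fm\otimes\overline\QQ_\ell\cong\bigoplus_{\pi\in\cB}(\xi_\pi\oplus\xi_\pi^{-1}).
\]
The trivial character occurs twice, by Theorem \ref{thm:rigid}. So $\xi$ occurs twice, and since $\xi\neq\xi^{-1}$ this proves the first claim.

Write $\rho_i$ for $\rho_{\pi_i}$, realized over $\overline\ZZ_\ell$ so that it reduces to $\rb$. For $i\in\{1,2\}$, Proposition \ref{pro:galois}(1) shows that $\rho_i|_{\Gamma_r}$ is a sum of two characters, which restrict to $\xi$ and $\xi^{-1}$ on inertia. It is diagonalizable over $\overline\ZZ_\ell$, because $\rb(\Frob_r)$ has distinct eigenvalues. Choose $\tau\in I_r$ with $\xi(\tau)=\zeta$. Let $H\in V\otimes\overline\FF_\ell$ be a matrix with eigenvalues $\pm1$ that commutes with $\rb(\Frob_r)$. Since $(\zeta^{-1}-1)/\lambda$ reduces to $-1$, we have
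\[
\rho_i(\tau)=1+\lambda X_i,
\]
where $X_i$ is integral and reduces to $H$ or $-H$.

The centralizer of $H$ in $V\otimes\overline\FF_\ell$ is the line through $H$, and this line is not stable under $\Gamma_F$. So there is a $g\in\Gamma_F$ with
\[
Y:=[H,\rb(g)H\rb(g)^{-1}]\neq0.
\]
Let $\kappa$ be the commutator of $\tau$ and $g\tau g^{-1}$. For integral matrices $P$ and $P'$, the commutator of $1+\lambda P$ and $1+\lambda P'$ is $1+\lambda^2[P,P']$ modulo $\lambda^3$. Hence $\rho_i(\kappa)=1+\lambda^2Y_i$, where $Y_i$ is integral and reduces to $Y$. Note that the sign in the reduction of $X_i$ has cancelled. Also $\rho_0(\kappa)=1$, because $\rho_0$ is unramified at $r$.

The conjugates of $\rb(c)$ span $V$, so there is a conjugate $c'$ of $c$ with $y:=\tr(\rb(c')Y)\neq0$. Set $\sigma:=c'\kappa$. Then $\rho_0(\sigma)=\rho_0(c')$ has eigenvalues $\pm1$, and $N$ is odd, so $\theta_{\pi_0}(\sigma)=0$. For $i\in\{1,2\}$ we have $\det\rho_i(\sigma)=-1$ and $\tr\rho_i(c')=0$, so
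\[
\tr\rho_i(\sigma)=\lambda^2\tr(\rho_i(c')Y_i).
\]
The last trace reduces to $y$, and $\nu(\lambda)=\frac1{\ell-1}$. An application of Lemma \ref{lem:lucas} completes the proof.
\end{proof}

\subsection{Cyclic Class Groups}\label{sec:res-cyc}

We now come to our main result.

\begin{thm}\label{thm:main}
Let $F$ be a totally real field, $\ell$ an odd prime and $n\geq1$. Let $S$ be a finite set of finite places of $F$, and for each $v\in S$ let $K_v$ be a quadratic \'etale $F_v$-algebra. Then there are infinitely many CM extensions $K$ of $F$ such that $K\otimes_FF_v\cong K_v$ for all $v\in S$, and $A(K)\cong\ZZ/\ell^n\ZZ$.
\end{thm}

It is enough to produce one such field for every choice of local conditions. Indeed, any given CM extension can be excluded by adding to $S$ a place that splits in it, and taking $K_v$ to be a field there.

We may enlarge $S$ so that it is as in \S~\ref{sec:prp-crv}, with $K_{v_1}$ a field. Choose $E$, $\Sigma$, $Q$ and $r$ as above. Choose algebras $K_v$ for $v\in\Sigma\setminus S$ as well, and use the choice at $v_2$ to arrange that
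\[
[F:\QQ]+\#Q+\#\{v\in\Sigma\mid K_v\text{ is a field}\}
\]
is even. Let $B$ be the totally definite quaternion algebra whose finite ramified places are those in $Q$ and those $v\in\Sigma$ for which $K_v$ is a field. We impose the local conditions with the following test functions.

\begin{lem}\label{lem:test}
For each $v\in\Sigma$ there are a compact open subgroup $U_v\subset G_v$, a double coset $C_v$ of $U_v$ and a sign $s_v$ with the following properties.
\begin{enumerate}
\item Every element of $C_v$ generates an algebra isomorphic to $K_v$. If $K_v$ is split then the ratio of its eigenvalues has valuation $\pm N$.
\item Suppose that $\pi$ occurs on $X$ and is congruent to $E$. Then the trace of the indicator function of $C_v$ on $\pi_v^{U_v}$ is $s_v$ if $\pi_v=\St\otimes\chi_v$, and is $0$ otherwise.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{Suppose that $K_v$ is split.} Let $U_v$ be the Iwahori subgroup, and set $C_v:=U_v\diag(\varpi_v^N,1)U_v$. Each element of $C_v$ is represented by an integral matrix with unit trace and determinant of valuation $N$, which gives part 1. If $\pi_v^{U_v}\neq0$ then $\pi_v$ is unramified or a twist of $\St$, so $\pi_v=\St\otimes\chi_v$ by Lemma \ref{lem:local}. Then $\pi_v^{U_v}$ is a line, and $C_v$ acts on it by $\chi_v(\varpi_v)^N$.

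\emph{Suppose that $K_v=F_v(\sqrt D)$ is a field and $v\nmid2$.} Let $U_v$ be the kernel of $\Nrd:G_v\to F_v^\times/F_v^{\times2}$. Let $C_v$ be the fibre over the class of $D$ if $K_v$ is unramified, and over the class of $-D$ otherwise. Consider $x\in C_v$, with a lift of reduced trace $t$ and reduced norm $m$. If $\ord_v(m)$ is odd then $t^2-4m$ lies in the square class of $-m$. If $m$ is a non-square unit then $t^2-4m$ is a unit, so the field that $x$ generates is unramified. This gives part 1. The irreducible representations with $U_v$-fixed vectors are the characters $\chi\circ\Nrd$, so part 2 follows from Lemma \ref{lem:local}.

\emph{Suppose that $K_v$ is a field and $v\mid2$.} Embed $K_v^\times/F_v^\times$ in $G_v$, and let $\Lambda$ be its Sylow $\ell$-subgroup. This is finite, and is trivial if $K_v$ is ramified. Choose $x\in K_v^\times/F_v^\times$ outside $\Lambda$, and take it to be the class of a uniformizer if $K_v$ is ramified. Let $G_v^0\subset G_v$ be the subgroup of index $2$ on which $\ord_v\circ\Nrd$ is even. The elements that generate a copy of $K_v$ form an open set, so there is an open normal subgroup $P$ of $G_v$, contained in $G_v^0$, such that $x\Lambda P$ lies in this set. Put $U_v:=\Lambda P$ and $C_v:=xU_v=U_vx$. Then part 1 holds.

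If $\pi_v$ is a twist of $\St$ then it is $\St\otimes\chi_v$, and the trace is $\chi_v(\Nrd x)$. Otherwise $\pi_v$ is supercuspidal. Since $\rb(I_v)$ is an $\ell$-group, $\rho_\pi(I_v)$ is pro-$\ell$. So $\rho_\pi|_{\Gamma_v}$ is induced from a tame character $\omega$ of the unramified quadratic extension, whose restriction to the units is non-trivial of $\ell$-power order. By the explicit correspondence in level zero (see \cite{BH}), the transfer of $\pi_v$ is two-dimensional and induced from $G_v^0$, and the units of the unramified quadratic extension act on it by $\omega\oplus\omega^{-1}$. If $K_v$ is ramified then $C_v$ is disjoint from $G_v^0$, so the trace is $0$. If $K_v$ is unramified then $\Lambda$ has no non-zero fixed vector, so the trace is again $0$.
\end{proof}

Define $U=\prod_vU_v$ by Lemma \ref{lem:test} for $v\in\Sigma$, and by taking $U_v=G_v$ for $v\in Q$, $U_r=U_1(r)$, and $U_v=\PGL_2(\OO_v)$ elsewhere. Let $1\neq\delta\in\Delta$, and let $p_1,\dots,p_k$ be distinct places outside $\Sigma\cup Q\cup\{r\}$, where $k\geq0$. Define $\phi=\phi(\delta;p_1,\dots,p_k)$ by letting $\phi_v$ be
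\begin{itemize}
\item the indicator function of $C_v$ for $v\in\Sigma$,
\item the indicator function of the fibre of (\ref{eqn:Delta}) over $\delta$ for $v=r$,
\item the function $\Psi_{p_i}$ for $v=p_i$, and
\item the indicator function of $U_v$ otherwise.
\end{itemize}
The numbers $\tr\phi$ are the twined traces of \S~\ref{sec:int-mth}. Note that $\phi(1)=0$, because $\delta\neq1$.

\begin{pro}\label{pro:divisible}
Suppose that no CM extension $K$ satisfies both $K\otimes_FF_v\cong K_v$ for all $v\in\Sigma$, and $A(K)\cong\ZZ/N\ZZ$. Then every twined trace $\tr\phi(\delta;p_1,\dots,p_k)$ is divisible by $\ell^2N$.
\end{pro}
\begin{proof}
Let $\gamma$ make a non-zero contribution to (\ref{eqn:trace}), and write $K=K_\gamma$ and $z=z_\gamma$. By Lemma \ref{lem:test} the field $K$ satisfies the local conditions at $\Sigma$.

We claim that all the valuations of $z$ are divisible by $N$. Above a place that does not split in $K$ the valuation is $0$, because $z\overline z=1$. Above a split place $z$ is the ratio of the eigenvalues of $\gamma$. Its valuation is $\pm N$ if that place is in $\Sigma$ or is one of the $p_i$, by Lemmas \ref{lem:test} and \ref{lem:Psi}. At any other split place $\gamma$ lies in a compact subgroup, so the valuation is $0$.

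At $r$ the element $\gamma$ is conjugate to an element of $U_0(r)$ whose diagonal entries $a$ and $d$ are such that $a/d$ is not an $\ell$-th power modulo $r$. In particular $a\not\equiv d$. So $r$ splits in $K$, and $z$ reduces to $(a/d)^{\pm1}$ at the places above $r$. Hence $z$ is not an $\ell$-th power in $K$. By Lemmas \ref{lem:torsion} and \ref{lem:nagell} the group $A(K)$ has an element of order $N$. By hypothesis that element does not generate $A(K)$, so $\ell N$ divides $\#A(K)$.

Finally, consider a non-zero term in the sum (\ref{eqn:orb}) for $O_r(\gamma)$. We have $\gamma\in Z_r^c$, and $x^{-1}\gamma x$ has order $\ell$ in $U_0(r)/U_1(r)$. So $\gamma$ has order $\ell$ in $Z_r^c/(Z_r\cap xU_1(r)x^{-1})$, and the index in that term is divisible by $\ell$. Thus $\ell$ divides $O_r(\gamma)$, and each term of (\ref{eqn:trace}) lies in $\ell^2N\ZZ_{(\ell)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
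We assume the hypothesis of Proposition \ref{pro:divisible}, and derive a contradiction. Let $\mathcal S$ be the finite set of $\pi$ that occur on $X$ with $\pi^U\neq0$. For $\pi\in\mathcal S$ let $m_\pi(\delta)$ be the product of the traces of $\phi_v$ on $\pi_v^{U_v}$, over $v\in\Sigma\cup Q\cup\{r\}$. By Lemma \ref{lem:Psi} we have
\[
\tr\phi(\delta;p_1,\dots,p_k)=\sum_{\pi\in\mathcal S}m_\pi(\delta)\prod_{i=1}^k\theta_\pi(\Frob_{p_i}).
\]
By Chebotarev's theorem, any $k$ conjugacy classes in the image of $\bigoplus_{\pi\in\mathcal S}\rho_\pi$ can be approximated by Frobenius classes of $k$ distinct places. So Proposition \ref{pro:divisible} and continuity give
\begin{gather}\label{eqn:all}
\sum_{\pi\in\mathcal S}m_\pi(\delta)\prod_{i=1}^k\theta_\pi(\sigma_i)\in\ell^2N\overline\ZZ_\ell
\end{gather}
for all $\delta\neq1$, all $k\geq 0$, and all $\sigma_1,\dots,\sigma_k\in\Gamma_F$.

Next we remove the representations that are not congruent to $E$. For any $\pi$ and $g$, the reduction of $\theta_\pi(g)$ is the $N$-th power of the reduction of $\tr\rho_\pi(g)$, and the $N$-th power map is injective on $\overline\FF_\ell$. So, by the Brauer--Nesbitt theorem, for each $\pi'\in\mathcal S$ that is not congruent to $E$ there is a $g_{\pi'}\in\Gamma_F$ such that $\theta_{\pi'}(g_{\pi'})$ does not reduce to $(\tr\rb(g_{\pi'}))^N$. Set
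\[
e(\pi):=\prod_{\pi'}\bigl(\theta_\pi(g_{\pi'})-\theta_{\pi'}(g_{\pi'})\bigr),
\]
where the product is over these $\pi'$. Then $e(\pi)=0$ if $\pi\in\mathcal S$ is not congruent to $E$. If $\pi$ is congruent to $E$ then $e(\pi)$ is a unit, and its reduction $\overline e$ does not depend on $\pi$.

Suppose that $\pi\in\mathcal S$ is congruent to $E$. By Lemma \ref{lem:test} and (\ref{eqn:xi}) we have $m_\pi(\delta)=0$ unless $\pi\in\cB$. Every $\pi\in\cB$ belongs to $\mathcal S$, and satisfies
\[
m_\pi(\delta)=s\bigl(\xi_\pi(\delta)+\xi_\pi^{-1}(\delta)\bigr),\qquad s:=\prod_{v\in\Sigma}s_v.
\]
Take $\sigma$ as in Theorem \ref{thm:module}. Expanding $e(\pi)\theta_\pi(\sigma)$, and applying (\ref{eqn:all}) to each monomial, we obtain
\[
t(\delta):=\sum_{\pi\in\cB}\bigl(\xi_\pi(\delta)+\xi_\pi^{-1}(\delta)\bigr)e(\pi)\theta_\pi(\sigma)\in\ell^2N\overline\ZZ_\ell\qquad(\delta\neq1).
\]

Now consider
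\[
W:=\sum_{\delta\in\Delta}(\xi(\delta)-1)\,t(\delta),
\]
in which the term with $\delta=1$ vanishes. Each $\xi(\delta)-1$ is divisible by $\lambda$, so
\begin{gather}\label{eqn:lower}
\nu(W)\geq n+2+\frac1{\ell-1}.
\end{gather}
On the other hand, orthogonality of characters and the first part of Theorem \ref{thm:module} give
\[
W=\ell\bigl(e(\pi_1)\theta_{\pi_1}(\sigma)+e(\pi_2)\theta_{\pi_2}(\sigma)-2e(\pi_0)\theta_{\pi_0}(\sigma)\bigr).
\]
By the second part of that theorem, $W/(\ell N\lambda^2)$ is integral and reduces to $2\overline ey\neq0$. Therefore
\[
\nu(W)=n+1+\frac2{\ell-1}.
\]
Since $\ell\geq3$ this contradicts (\ref{eqn:lower}), and the theorem follows.
\end{proof}

If $\ell$ does not divide the class number of $F$ then $A(K)$ is the whole Sylow $\ell$-subgroup of $\Cl(K)$. Taking $F=\QQ$ we obtain the answer to the questions of \S~\ref{sec:int-mtv}.

\begin{cor}\label{cor:main}
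For every odd prime $\ell$ and every $n\geq1$ there are infinitely many imaginary quadratic fields whose class group has a Sylow $\ell$-subgroup that is cyclic of order $\ell^n$. These fields may be taken to have prescribed completions at any finite set of primes.
\end{cor}

Together with \cite{DMW}, this shows that every non-trivial cyclic group of prime power order is a Sylow subgroup of infinitely many imaginary quadratic class groups.

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}
\small
\bibitem{AC} N.~C. Ankeny and S. Chowla. On the divisibility of the class number of quadratic fields. \emph{Pacific J. Math.} 5 (1955).
\bibitem{BRR} O. Beckwith, M. Raum and O.~K. Richter. Imaginary quadratic fields with $\ell$-torsion-free class groups and specified split primes. arXiv:2305.19272.
\bibitem{BH} C.~J. Bushnell and G. Henniart. \emph{The Local Langlands Conjecture for $\GL(2)$}. Springer, 2006.
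\bibitem{Car} H. Carayol. Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert. \emph{Ann. Sci. \'Ecole Norm. Sup.} 19 (1986).
\bibitem{CDM1} M.~C.~N. Cheng, J.~F.~R. Duncan and M.~H. Mertens. Class numbers, cyclic simple groups and arithmetic. \emph{J. London Math. Soc.} (2023).
\bibitem{CDM2} M.~C.~N. Cheng, J.~F.~R. Duncan and M.~H. Mertens. Class numbers, congruent numbers and umbral moonshine. arXiv preprint, June 2023.
\bibitem{CL} H. Cohen and H.~W. Lenstra, Jr. Heuristics on class groups of number fields. In \emph{Lecture Notes in Math.} 1068, Springer, 1984.
\bibitem{DMW} C. Dominguez, S.~J. Miller and S. Wong. Quadratic fields with cyclic $2$-class groups. arXiv:1211.2605.
\bibitem{Ell} J.~S. Ellenberg. Recent progress around Cohen--Lenstra heuristics. S\'eminaire Bourbaki 1251, arXiv:2606.06024.
\bibitem{FLS} N. Freitas, B.~V. Le Hung and S. Siksek. Elliptic curves over real quadratic fields are modular. \emph{Invent. Math.} 201 (2015).
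\bibitem{Har} P. Hartung. Proof of the existence of infinitely many imaginary quadratic fields whose class number is not divisible by $3$. \emph{J. Number Theory} 6 (1974).
\bibitem{Hoa} T. Ho\`ang. Relative class numbers of CM extensions: valuation bounds and indivisibility. arXiv:2611.36495.
\bibitem{JL} H. Jacquet and R.~P. Langlands. \emph{Automorphic Forms on $\GL(2)$}. Lecture Notes in Math. 114, Springer, 1970.
\bibitem{KR} C. Khare and R. Ramakrishna. Finiteness of Selmer groups and deformation rings. \emph{Invent. Math.} 154 (2003).
\bibitem{Kis} M. Kisin. Crystalline representations and $F$-crystals. In \emph{Progr. Math.} 253, Birkh\"auser, 2006.
\bibitem{KO} W. Kohnen and K. Ono. Indivisibility of class numbers of imaginary quadratic fields and orders of Tate--Shafarevich groups of elliptic curves with complex multiplication. \emph{Invent. Math.} 135 (1999).
\bibitem{Nag} T. Nagell. \"Uber die Klassenzahl imagin\"ar-quadratischer Zahlk\"orper. \emph{Abh. Math. Sem. Univ. Hamburg} 1 (1922).
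\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg. \emph{Cohomology of Number Fields}. Second edition, Springer, 2008.
\bibitem{Ram} R. Ramakrishna. Deforming Galois representations and the conjectures of Serre and Fontaine--Mazur. \emph{Ann. of Math.} 156 (2002).
\bibitem{Rib} K.~A. Ribet. Raising the levels of modular representations. In \emph{Progr. Math.} 81, Birkh\"auser, 1990.
\bibitem{Ser} J.-P. Serre. Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques. \emph{Invent. Math.} 15 (1972).
\bibitem{Sil} J.~H. Silverman. \emph{Advanced Topics in the Arithmetic of Elliptic Curves}. Springer, 1994.
\bibitem{Ski} C. Skinner. A note on the $p$-adic Galois representations attached to Hilbert modular forms. \emph{Doc. Math.} 14 (2009).
\bibitem{Smi} A. Smith. $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture. arXiv:1702.02325.
\bibitem{Sou} K. Soundararajan. Divisibility of class numbers of imaginary quadratic fields. \emph{J. London Math. Soc.} 61 (2000).
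\bibitem{Tay1} R. Taylor. On Galois representations associated to Hilbert modular forms. \emph{Invent. Math.} 98 (1989).
\bibitem{Tay2} R. Taylor. On icosahedral Artin representations, II. \emph{Amer. J. Math.} 125 (2003).
\bibitem{TW} R. Taylor and A. Wiles. Ring-theoretic properties of certain Hecke algebras. \emph{Ann. of Math.} 141 (1995).
\bibitem{Wil} A. Wiles. On class groups of imaginary quadratic fields. \emph{J. London Math. Soc.} 92 (2015).
\bibitem{Yam} Y. Yamamoto. On unramified Galois extensions of quadratic number fields. \emph{Osaka J. Math.} 7 (1970).
\end{thebibliography}

\end{document}
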